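# Universality of wave breaking in the Calogero–Moser chain

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the continuum limit of the classical Calogero–Moser chain at all macroscopic times. The initial density and velocity are analytic and need not be small or decaying. When the lattice spacing is of order $\epsilon$, the particle positions agree to within $O(\epsilon^2)$ with the zeros of a determinant of contour integrals whose size does not depend on $\epsilon$. Evaluating this determinant gives the multiphase structure of the dispersive shocks, including their phases. At a generic gradient catastrophe it gives a universal profile, which is the Pearcey profile found by Blackstone, Miller and Mitchell for the Benjamin–Ono equation. The method carries their analysis of coalescing saddle points over to a particle system with two families of characteristics.

## 1. Introduction

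The Calogero–Moser chain is the system of Newton equations
$$\ddot x_j=2\epsilon^2\sum_{k\ne j}\frac1{(x_j-x_k)^3},\qquad j\in\mathbb Z,\quad \epsilon>0. \tag{1.1}$$
We sample its initial state from a density $\rho_0$ and a velocity $v_0$:
$$x_j(0)=q_j,\qquad \dot x_j(0)=v_0(q_j),\qquad s(q_j)=\epsilon j,\qquad s(y):=\int_0^y\rho_0 . \tag{1.2}$$
Throughout, **$\rho_0$ and $v_0$ are holomorphic and bounded in a strip around $\mathbb R$, real on $\mathbb R$, and $\inf_{\mathbb R}\rho_0>0$.** Localized pulses, smooth steps and periodic profiles are all allowed. Periodic data with $N$ particles per period give Sutherland's $N$-body system on a circle.

The formal limit $\epsilon\to0$ is the gas dynamics system
$$\rho_t+(\rho v)_x=0,\qquad v_t+vv_x+\pi^2\rho\rho_x=0 .$$
Its Riemann invariants $r^\pm=v\pm\pi\rho$ each solve $r_t+rr_x=0$. The characteristics through $(t,x)$ start at the real zeros of
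$$a_\pm(y)=a_\pm(y;t,x):=y-x+t\,r_0^\pm(y),\qquad r_0^\pm:=v_0\pm\pi\rho_0 . \tag{1.3}$$
The *caustic locus* $\mathcal C$ is the set of $(t,x)$ at which $a_+$ or $a_-$ has a multiple real zero.

**Definition 1.1.** A point $(t_c,x_c)$ with $t_c>0$ is a *generic gradient catastrophe point* if at this point $a_+$ has a single real zero $y_c$, of order exactly three, and $a_-$ has a single real zero $y_*$, which is simple.

For example, the first breaking is of this kind if $(r_0^+)'$ attains a negative, nondegenerate global minimum that is smaller than $\inf (r_0^-)'$. Breaking in the other family is covered by the reflection $x\mapsto-x$.

Polychronakos [19] studied waves in the continuum description of (1.1). Abanov, Bettelheim and Wiegmann [1, 2] described the Calogero fluid by a bidirectional Benjamin–Ono equation, and predicted that steepening waves turn into modulated oscillations. A kinetic description of the averaged motion is proposed in [6]. For the chain itself, Ingimarson and Pego [14] derived the Benjamin–Ono equation formally for small long waves, and Wright [22] justified this approximation. To our knowledge, the motion of the particles at and after the breaking of a large wave has not been determined rigorously.

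For local dispersion, Dubrovin [10] conjectured that breaking is governed by a solution of the second Painlevé-I equation. Claeys and Grava [7] proved this for the Korteweg–de Vries equation, and [11] extends the conjecture to two-component systems. The weak continuum limit of the Toda lattice was found in [8]. The Benjamin–Ono equation lies outside Dubrovin's class [16]. Starting from Gérard's formula [13], Blackstone, Gassot, Gérard and Miller wrote its solution for rational data in terms of determinants of contour integrals [3], and obtained multiphase asymptotics [4]. Blackstone, Miller and Mitchell [5] let the saddle points of these integrals coalesce and found the universal breaking profile. See [12] for a survey.

We solve the corresponding problem for the particle system (1.1)–(1.2), following the approach of [3, 4, 5].

### 1.1. Asymptotic behavior at an arbitrary point

#### 1.1.1. Formulation of main result

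Fix $(t_0,x_0)$ with $t_0>0$. At this point the real zeros of $a_\pm$ have odd total multiplicity $2J_\pm+1$. Put
$$M:=J_++J_-+1 .$$
For nearby $(t,x)$, let $\Pi_\pm$ be the monic polynomial whose roots are the zeros of $a_\pm$ issuing from these. For real $x$, the function $g_\pm:=(1+y^2)^{J_\pm}a_\pm/\Pi_\pm$ is positive on $\mathbb R$. With $\mathcal Hf(y):=\frac1\pi\,\mathrm{p.v.}\!\int f(\zeta)(y-\zeta)^{-1}d\zeta$, define
$$G:=\frac{\sqrt{g_+g_-}\;\exp\big(\frac i2\mathcal H\log(g_-/g_+)\big)}{(y-i)^{J_+}(y+i)^{J_-}} . \tag{1.4}$$
This function continues holomorphically in $y$, $t$ and $x$ (Section 2.3). Also define
$$S_\pm(y):=\frac{(y-x)^2}{2t}+\int_0^yr_0^\pm,\qquad S:=\frac{S_++S_-}2,\qquad Q:=\frac{\sin(\pi s/\epsilon)}{\sqrt{\rho_0}} .$$
Then $tS_\pm'=a_\pm$ and
$$Qe^{-iS/\epsilon}=\frac{e^{-iS_-/\epsilon}-e^{-iS_+/\epsilon}}{2i\sqrt{\rho_0}} . \tag{1.5}$$

On the boundary of a thin strip $|\operatorname{Im}y|\le\delta$, the function (1.5) has $M+1$ valleys. We mark them by points $b_0,\dots,b_M$, as specified in Lemma 2.2. For a polynomial $P$, let
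$$I_n[P]:=\int_{b_0}^{b_n}P\,G\,Q\,e^{-iS/\epsilon}\,dy,\qquad D(t,x;\epsilon):=\det\big(I_n[y^{k-1}]\big)_{n,k=1}^M . \tag{1.6}$$
Let $P_*(y)$ be the determinant with rows $(I_n[1],\dots,I_n[y^M])$, $1\le n\le M$, and last row $(1,y,\dots,y^M)$. Its coefficient of $y^M$ is $D$, and $I_n[P_*]=0$ for every $n$. We write $\|P\|$ for the Euclidean norm of the coefficients of $P$.

**Theorem 1.2 (particles as zeros of a determinant).** *There are a neighborhood $\mathcal U\subset\mathbb R^2$ of $(t_0,x_0)$ and a constant $C$ such that the following hold for all small $\epsilon$.*

1. *If $(t,x_j(t))\in\mathcal U$, then $D(t,\cdot\,;\epsilon)$ has exactly one zero, counted with multiplicity, in the disc $|x-x_j(t)|<C\epsilon^2$.*
2. *If $(t,\operatorname{Re}x)\in\mathcal U$, $|\operatorname{Im}x|\le\epsilon$ and $\Delta:=\min_j|x-x_j(t)|\ge C\epsilon^2$, then*
$$|D(t,x;\epsilon)|\ge C^{-1}\|P_*\|\min(1,\Delta/\epsilon)>0 .$$

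No nondegeneracy is assumed, so $(t_0,x_0)$ may lie on caustics of any order and of both families.

#### 1.1.2. Comparison with Benjamin–Ono

The determinants in [3] are exact, and their size is set by the number of poles of the data. Here $D$ is approximate, and its size is set by the number of characteristics through $(t_0,x_0)$. The single factor $G$ takes the place of all the distant complex saddle points, so the data need not be rational. The factor $Q$ has no counterpart in [3]. It carries the lattice and couples the two families of characteristics.

### 1.2. Asymptotic behavior inside the dispersive shocks

#### 1.2.1. Formulation of main result

Let $(t,x)\notin\mathcal C$, and form $J_\pm$, $M$ and $G$ at this point. Let $y_1<\dots<y_{2M}$ be the real zeros of $a_+a_-$, with $y_n$ a zero of $a_{\sigma_n}$, $\sigma_n=\pm1$. Then $R_n:=(x-y_n)/t$ are the branches of the multivalued Riemann invariants. Set
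$$\begin{aligned}
\varphi_n&:=-\frac{S_{\sigma_n}(y_n)}\epsilon+\arg G(y_n)-\frac\pi4\big(2\sigma_n+\operatorname{sgn}a'_{\sigma_n}(y_n)\big),\qquad \theta_j:=\varphi_{2j-1}-\varphi_{2j},\\
\beta_{jk}&:=\frac14\log\frac{(R_{2j-1}-R_{2k-1})(R_{2j}-R_{2k})}{(R_{2j-1}-R_{2k})(R_{2j}-R_{2k-1})},\qquad j<k,
\end{aligned}$$
and define the real function
$$Z(t,x;\epsilon):=\sum_{\kappa\in\{\pm1\}^M}\exp\Big(\sum_{j<k}\beta_{jk}\kappa_j\kappa_k+\frac i2\sum_j\kappa_j\theta_j\Big). \tag{1.7}$$

**Theorem 1.3 (multiphase asymptotics).** *Let $\mathcal K$ be a compact subset of $\{t>0\}\setminus\mathcal C$. There is $C$ such that the following hold for all small $\epsilon$. Each particle with $(t,x_j(t))\in\mathcal K$ is within $C\epsilon^2$ of exactly one real zero of $Z(t,\cdot\,;\epsilon)$. Each real zero $x$ with $(t,x)\in\mathcal K$ is within $C\epsilon^2$ of exactly one particle.*

#### 1.2.2. Comparison with Benjamin–Ono

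Before breaking, $M=1$ and $Z=2\cos(\theta_1/2)$, so the particles form a slowly varying lattice. Each fold in either family adds one phase, and
$$\epsilon\,\partial_x\theta_j=R_{2j}-R_{2j-1}+O(\epsilon),\qquad \epsilon\,\partial_t\theta_j=\tfrac12\big(R_{2j-1}^2-R_{2j}^2\big)+O(\epsilon).$$
The modulation parameters $R_n$ obey uncoupled Burgers equations, as they do for Benjamin–Ono [4, 9]. Formula (1.7) also covers collisions of right-moving and left-moving shocks.

### 1.3. Asymptotic behavior near the critical point

#### 1.3.1. Formulation of main result

As in [5], let
$$\tau(T,X):=\int_{\infty e^{-7\pi i/8}}^{\infty e^{-3\pi i/8}}e^{i(\zeta^4-T\zeta^2-X\zeta)}\,d\zeta,\qquad U:=-2\operatorname{Im}\partial_X\log\tau .$$
By Lemma 5.1, $\tau$ has no zeros in $\mathbb R^2$. At a generic gradient catastrophe point put $r_c:=r_0^+(y_c)$, $r_*:=r_0^-(y_*)$ and $\gamma:=(r_0^+)'''(y_c)>0$. Define
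$$\lambda:=\frac1{t_c}\Big(\frac{24\epsilon}\gamma\Big)^{1/4},\qquad T:=\frac{\lambda^2(t-t_c)}{2\epsilon},\qquad X:=\frac{\lambda\big(x-x_c-r_c(t-t_c)\big)}\epsilon .$$

**Theorem 1.4 (universality at the gradient catastrophe point).** *Let $(t_c,x_c)$ be a generic gradient catastrophe point, and evaluate $X$ at $x=x_j(t)$. Uniformly for $(T,X)$ in compact subsets of $\mathbb R^2$,*
$$\begin{aligned}
\dot x_j+\frac{\pi\epsilon}{x_{j+1}-x_j}&=r_c+\lambda\,U(T,X)+O(\epsilon^{1/2}),\\
\dot x_j-\frac{\pi\epsilon}{x_{j+1}-x_j}&=r_*+O(\epsilon^{1/2}).
\end{aligned} \tag{1.8}$$
*In the same region, the particle positions are within $O(\epsilon^{5/4})$ of the solutions $x$ of $\Theta_0\in2\pi\mathbb Z$, where*
$$\Theta_0:=\frac{S_+(y_c)-S_-(y_*(t,x))}\epsilon-2\arg\tau(T,X)-\frac{T^2}2+\phi_c . \tag{1.9}$$
*Here $y_*(t,x)$ is the zero of $a_-$ near $y_*$, and $\phi_c:=\arg G(y_*)-\arg G(y_c)$ is evaluated at $(t_c,x_c)$.*

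#### 1.3.2. Comparison with Benjamin–Ono

The left-hand sides of (1.8) are the Riemann invariants measured on a single bond. The first has exactly the profile and scaling obtained in [5], applied to $u_0=r_0^+/2$ with dispersion parameter $\epsilon/2$. The chain therefore breaks in the Benjamin–Ono class, with amplitude of order $\epsilon^{1/4}$, and not in Dubrovin's class, where the order is $\epsilon^{2/7}$.

Theorem 1.2 also holds at the edges of the shocks, but we do not evaluate $D$ there. We do not treat non-analytic data or vacuum.

## 2. Setup

### 2.1. Solution formula for the chain

We use Moser's Lax matrix [18] and the projection method [15, 20]. On $\ell^2(\mathbb Z)$, with inner product conjugate-linear in the first argument, let
$$Y:=\operatorname{diag}(q_j),\qquad L_{jj}:=v_0(q_j),\qquad L_{jk}:=\frac{i\epsilon}{q_j-q_k}\quad(j\ne k).$$
The Montgomery–Vaughan inequality [17] states that the matrix $((q_j-q_k)^{-1})_{j\ne k}$ has norm at most $\pi/\inf_j(q_{j+1}-q_j)$. Hence
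$$\|L\|\le\Lambda:=1+\sup_{\mathbb R}|v_0|+\pi\sup_{\mathbb R}\rho_0 .$$
Let $\mathbf 1$ be the constant sequence $1$. It can be paired with any element of $\operatorname{dom}Y\subset\ell^1$.

**Lemma 2.1.** *The eigenvalues $x_j(t)$ of $A(t):=Y+tL$ are simple and solve (1.1)–(1.2). They satisfy $x_{j+1}-x_j\ge\epsilon/\Lambda$ and $|\ddot x_j|\le C/\epsilon$. There is an orthonormal eigenbasis $(\phi_j)$ with $\langle\phi_j,\mathbf 1\rangle=1$.*

*Proof.* The operators $A(t)$ form an analytic self-adjoint family with compact resolvent. Their eigenvalues can therefore be labeled analytically in $t$ [21, Theorem VII.3.9]. For $u,w\in\operatorname{dom}Y$,
$$\langle Au,Lw\rangle-\langle Lu,Aw\rangle=i\epsilon\big(\langle u,\mathbf 1\rangle\langle\mathbf 1,w\rangle-\langle u,w\rangle\big),$$
as one checks on finitely supported sequences and extends by continuity.

If $u=w$ is an eigenvector, this gives $|\langle u,\mathbf 1\rangle|=\|u\|$. Simplicity and the normalization follow. Taking $u=\phi_j$ and $w=\phi_k$ gives $\langle\phi_j,L\phi_k\rangle=i\epsilon/(x_j-x_k)$, and hence the gap bound.

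Perturbation theory gives $\dot x_j=\langle\phi_j,L\phi_j\rangle$ and
$$\ddot x_j=2\sum_{k\neq j}\frac{|\langle\phi_j,L\phi_k\rangle|^2}{x_j-x_k},$$
which is (1.1). The bound on $\ddot x_j$ follows from the gap bound. ∎

On configurations whose gaps are bounded below, the force in (1.1) is Lipschitz for the $\ell^\infty$ distance. The solution is therefore unique among those whose displacements are bounded, and whose gaps are bounded below, locally in time.

### 2.2. Critical points and contours

Shrink the strip of analyticity so that $\rho_0'$ and $v_0'$ are bounded and $\operatorname{Re}\rho_0\ge c_0>0$. Then $\operatorname{Im}s(z)/\operatorname{Im}z\ge c_0$, and the zeros of $Q$ are exactly the $q_j$. Since $S_+-S_-=2\pi s$, the function
$$\ell:=\max(\operatorname{Im}S_+,\operatorname{Im}S_-)$$
equals $\operatorname{Im}S_\pm$ where $\pm\operatorname{Im}z\ge0$. The modulus of (1.5) is $O(e^{\ell/\epsilon})$.

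**Lemma 2.2.** *Let $(t,x)=(t_0,x_0)$, and let $\delta>0$ be sufficiently small.*

1. *On the line $\operatorname{Im}z=\pm\delta$, the set $\{\ell<0\}$ consists of $J_\pm+1$ intervals. One of them is unbounded, to the left on the upper line and to the right on the lower line.*
2. *Choose a point in each bounded interval, and mark the unbounded ones by $b_0:=-\infty+i\delta$ and $b_M:=+\infty-i\delta$. Call these markers $b_0,\dots,b_M$. There is $d>0$ such that, if $|\ell_0|<d$, every point of the strip $|\operatorname{Im}z|\le\delta$ with $\ell<\ell_0$ can be joined to a marker by a path on which $\ell<\ell_0$. The path stays in the same closed half of the strip.*

*Proof.* We treat the upper half; the lower half is symmetric. We have
$$t\,\ell(y+i\delta)=\int_0^\delta\operatorname{Re}a_+(y+ib)\,db .$$
For large fixed $K$ and small $\delta$, this has the sign of $a_+(y)$ at distance at least $K\delta$ from the real zeros of $a_+$. Near a zero $y'$ of order $m$, put $y=y'+\delta\xi$. Then $\delta^{-m-1}\ell$ converges in $C^1_{\rm loc}$ to a nonzero multiple of $\operatorname{Im}(\xi+i)^{m+1}$, which has $m$ simple real zeros. So $\ell$ has exactly $2J_++1$ zeros on the upper line, all simple, and it tends to $\pm\infty$ as $y\to\pm\infty$. This proves (1).

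It follows that, for small $|\ell_0|$, each interval of $\{\ell<\ell_0\}$ on the upper line contains a marker. Let $\Omega$ be a component of $\{\ell<\ell_0\}$ in the closed upper half of the strip. We show that $\Omega$ meets the upper line.

Far to the left, $\ell$ decreases with $\operatorname{Im}z$, and far to the right it increases. If $\Omega$ meets $\mathbb R$, where $\ell=0$, then it contains $\mathbb R$ and reaches the upper line far to the left. If $\Omega$ meets neither boundary line, then it is bounded, by the same monotonicity. In that case the harmonic function $\ell$ equals $\ell_0$ on $\partial\Omega$ and is smaller inside, which is impossible. ∎

We keep $\delta$ and the markers fixed as $(t,x)$ varies. We also require that $2\delta<1$, that $|\operatorname{Im}z|\le2\delta$ lies inside the strip of analyticity, and that $a_\pm(\cdot\,;t_0,x_0)$ has only real zeros there. Paths to $b_0$ and $b_M$ end along the boundary lines. There $\ell\to-\infty$ linearly, so the integrals (1.6) converge.

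### 2.3. The amplitude $G$

The functions $\log g_\pm$ are holomorphic and $O(1/|y|)$ in $|\operatorname{Im}y|\le2\delta$. Cauchy integrals over the two boundary lines split them as
$$\log g_\pm=A_\pm^\uparrow+A_\pm^\downarrow .$$
Here $A_\pm^\uparrow$ belongs to the Hardy space $H^2$ of $\operatorname{Im}y>-2\delta$, and $A_\pm^\downarrow$ to that of $\operatorname{Im}y<2\delta$. Both are bounded on smaller half-planes. By the Plemelj formula,
$$G=e^{A_+^\downarrow+A_-^\uparrow}(y-i)^{-J_+}(y+i)^{-J_-},$$
which provides the continuation of (1.4). In particular $G=O(|y|^{1-M})$, and for real arguments
$$|G|^2=\frac{a_+a_-}{\Pi_+\Pi_-}. \tag{2.1}$$

Let $\deg P\le M$, and let $c$ be the coefficient of $y^M$ in $P$. Put $\Psi_\pm:=PG/a_\pm$. Then
$$\Psi_+=\frac{P\,(y+i)^{J_+-J_-}}{\Pi_+}\,e^{A_-^\uparrow-A_+^\uparrow},\qquad \Psi_-=\frac{P\,(y-i)^{J_--J_+}}{\Pi_-}\,e^{A_+^\downarrow-A_-^\downarrow}. \tag{2.2}$$
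Suppose that the roots of $\Pi_\pm$ lie in $|\operatorname{Im}y|<\nu/2$, for some fixed $\nu>0$. Then (2.2) shows that
$$\Psi_\pm-c\in H^2(\{\pm\operatorname{Im}y>\nu\}),\quad\text{with norm }O(\|P\|). \tag{2.3}$$

### 2.4. Structure of the proofs

Section 3 turns any solution $P$ of the $M$ linear equations $I_n[P]=0$ into an approximate solution of $(A-x)f=-i\epsilon t\,c\,\mathbf 1$. Self-adjointness then forces $c$ to be small exactly when $x$ is close to an eigenvalue. Sections 4 and 5 expand the integrals at simple and at coalescing saddle points, and then simplify the determinant.

## 3. Analysis near an arbitrary point. Proof of Theorem 1.2

In this section $t$ is real, $|\operatorname{Im}x|\le\epsilon$, and $(t,\operatorname{Re}x)$ lies in a small neighborhood of $(t_0,x_0)$. We let $P$ be any polynomial of degree at most $M$ with
$$I_1[P]=\dots=I_M[P]=0, \tag{3.1}$$
and $c$ is its coefficient of $y^M$. Implied constants do not depend on $\epsilon$, $P$, $t$ or $x$.

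### 3.1. Step 1: Expansion of integrals

Define
$$F(z):=\frac{e^{iS(z)/\epsilon}}{i\epsilon t}\int_{b_0}^zPGQ\,e^{-iS/\epsilon}\,dy,\qquad \Phi:=\frac FQ .$$
By (3.1), the lower limit $b_0$ may be replaced by any marker. Moreover,
$$(z-x+tv_0)F+i\epsilon tF'=PGQ. \tag{3.2}$$
Write $Q=Q_++Q_-$, where $Q_\pm:=\mp e^{\mp i\pi s/\epsilon}/(2i\sqrt{\rho_0})$.

**Lemma 3.1.** *There are $\nu,y_\infty>0$ such that, after the neighborhood is shrunk:*

*(a) $\Phi=\Psi_\pm+O\big(\epsilon\|P\|/(1+|z|)\big)$ for $\nu\le\pm\operatorname{Im}z\le2\nu$;*

*(b) $F=Q_+u_++Q_-u_-$ with $u_\pm=\Psi_\pm+O(\epsilon\|P\|/|z|)$, for $|\operatorname{Re}z|\ge y_\infty$ and $|\operatorname{Im}z|\le2\nu$.*

*Proof.* We require $\nu\le\delta/32$, and begin with (b).

Let $\operatorname{Re}z\le-y_\infty$, where $y_\infty$ is large. Join $z$ to $b_0$ by going vertically up to height $\delta$ and then to the left. On the vertical part, both $\operatorname{Im}S_\pm$ decrease at rate at least $|\operatorname{Re}z|/(2t)$. On the horizontal part,
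$$\operatorname{Im}S_\pm(y+i\delta)-\operatorname{Im}S_\pm(z)\le-\frac{\delta|y|}{2t},$$
so its contribution is exponentially small in $|z|/\epsilon$.

On the vertical part, integrate each term of (1.5) by parts once. The boundary term at $z$ contributes $Q_\pm\Psi_\pm$ to $F$. The derivative of $\Psi_\pm/\sqrt{\rho_0}$ is $O(\|P\|)$, so the remainder is $O(|Q_\pm|\epsilon\|P\|/|z|)$. For $\operatorname{Re}z\ge y_\infty$, go down and then right to $b_M$ instead. This proves (b).

In this region
$$\Psi_+-\Psi_-=-\frac{2\pi t\rho_0PG}{a_+a_-}=O(\|P\|/|z|), \tag{3.3}$$
and $Q_\mp/Q_\pm$ is exponentially small for $\pm\operatorname{Im}z\ge\nu$. So (b) implies (a) for $|\operatorname{Re}z|\ge y_\infty$.

Now choose $\nu$ so small that, at $(t_0,x_0)$, we have $|\ell|<d$ on the rectangle $|\operatorname{Re}z|\le y_\infty$, $|\operatorname{Im}z|\le2\nu$. Shrink the neighborhood so that (2.3) holds.

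Let $z_1$ be a point of the rectangle with $\operatorname{Im}z_1\ge\nu$. Since $S_+'(z_1)\ne0$, there is a short segment from $z_1$ on which $\ell$ decreases at a positive rate. By Lemma 2.2, its endpoint can be joined to a marker by a path on which $\ell$ stays below $\ell(z_1)$ by a fixed amount. These properties persist under small changes of $z_1$, $t$ and $x$.

Only the short segment contributes more than a relatively exponentially small amount, and on it $Q_-$ is negligible. Integration by parts gives $\Phi=\Psi_++O(\epsilon\|P\|)$ near $z_1$. A finite covering, together with the same argument in the lower half-plane, completes the proof. ∎

### 3.2. Step 2: An approximate eigenvector

We have $Q'(q_j)=(-1)^j\pi\sqrt{\rho_0(q_j)}/\epsilon$ and $Q''(q_j)=0$. Hence
$$\Phi(z)=\frac{f_j}{z-q_j}+\frac{F'(q_j)}{Q'(q_j)}+O(z-q_j),\qquad f_j:=\frac{F(q_j)}{Q'(q_j)} . \tag{3.4}$$
Since $Q_+(q_j)=-Q_-(q_j)$, Lemma 3.1(b) and (3.3) give $f_j=O(\epsilon\|P\|/|q_j|)$ for $|q_j|\ge y_\infty$. Thus $f\in\ell^2$.

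Lemma 3.1(b) also shows that $\Phi$ is bounded on the arcs $\operatorname{Re}s=\epsilon(j+\frac12)$, $|\operatorname{Im}z|\le2\nu$, as $|j|\to\infty$. We use these arcs to close contours.

Let $\Gamma_\pm:=\mathbb R\pm2i\nu$, oriented to the right, and define
$$\begin{aligned}
K(z)&:=c+\sum_k\frac{f_k}{z-q_k},\\
E(z)&:=\frac1{2\pi i}\int_{\Gamma_-}\frac{\Phi-\Psi_-}{\zeta-z}\,d\zeta-\frac1{2\pi i}\int_{\Gamma_+}\frac{\Phi-\Psi_+}{\zeta-z}\,d\zeta .
\end{aligned}$$
Apply the residue theorem to $(\Phi(\zeta)-c)/(\zeta-z)$ between $\Gamma_-$ and $\Gamma_+$, and use (2.3). This gives
$$K+E=\Phi\quad(|\operatorname{Im}z|<2\nu),\qquad K+E=\Psi_\pm\quad(\pm\operatorname{Im}z>2\nu). \tag{3.5}$$

For $g$ holomorphic in $|\operatorname{Im}z|<2\nu$, write
$$\|g\|_*:=\sup_{|b|<2\nu}\|g(\cdot+ib)\|_{L^2},\qquad \mathbf g:=(g(q_j))_j .$$
The mean value inequality on disjoint discs of radius comparable to $\epsilon$ gives $\|\mathbf g\|\lesssim\epsilon^{-1/2}\|g\|_*$. By Lemma 3.1(a) and the $L^2$ boundedness of Cauchy integrals,
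$$\|E\|_*\lesssim\epsilon\|P\|,\qquad \|\mathbf E\|\lesssim\epsilon^{1/2}\|P\|,\qquad |E(z)|\lesssim\epsilon\|P\|\quad(|\operatorname{Im}z|\ge1). \tag{3.6}$$

Evaluate (3.2) at $q_j$, divide by $Q'(q_j)$, and read off $F'(q_j)/Q'(q_j)$ from (3.4) and (3.5). The result is the componentwise identity
$$(A-x)f=-i\epsilon t\,(c\mathbf 1+\mathbf E). \tag{3.7}$$
It may be paired with any element of $\operatorname{dom}Y$. With $\hat f_j:=\langle\phi_j,f\rangle$ and $\hat E_j:=\langle\phi_j,\mathbf E\rangle$, Lemma 2.1 gives
$$(x-x_j)\hat f_j=i\epsilon t\,(c+\hat E_j). \tag{3.8}$$

### 3.3. Step 3: A lower bound

The next estimate replaces any nondegeneracy assumption on the saddle points.

**Lemma 3.2.** *For small $\epsilon$, $\|P\|\lesssim|c|+\|f\|$.*

*Proof.* Let $z$ lie on the segment $[i,1+i]$, and let $\mathcal R:=(Y-z)^{-1}$. The off-diagonal entries of $L\mathcal R-\mathcal RL$ are $i\epsilon(q_j-z)^{-1}(q_k-z)^{-1}$, and its diagonal entries vanish. Therefore
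$$\begin{aligned}
&\langle(A-x)f,\mathcal Rf\rangle-\langle\mathcal R^*f,(A-x)f\rangle\\
&\qquad=i\epsilon t\big(\langle f,\mathcal R\mathbf 1\rangle\langle\mathbf 1,\mathcal Rf\rangle-\langle f,\mathcal R^2f\rangle\big)+2i\operatorname{Im}x\,\langle f,\mathcal Rf\rangle .
\end{aligned}$$
Insert (3.7) on the left. Since $\langle\mathbf 1,\mathcal Rf\rangle=c-K(z)$ and $\langle f,\mathcal R\mathbf 1\rangle=\overline{c-K(\bar z)}$, we obtain
$$K(z)\overline{K(\bar z)}=|c|^2+\langle f,\mathcal R^2f\rangle-\frac{2\operatorname{Im}x}{\epsilon t}\langle f,\mathcal Rf\rangle+\langle\mathbf E,\mathcal Rf\rangle+\langle f,\mathcal R\mathbf E\rangle .$$
By (2.2), (3.5) and (3.6), it follows that
$$|P(z)P(\bar z)|\lesssim|\Psi_+(z)\Psi_-(\bar z)|\lesssim|c|^2+\|f\|^2+\epsilon\|P\|^2 .$$
If $P\neq0$, the polynomial $P(z)\overline{P(\bar z)}$ does not vanish identically on the segment. By compactness of the unit sphere of polynomials, its maximum modulus there is $\gtrsim\|P\|^2$. The term $\epsilon\|P\|^2$ can now be absorbed. ∎

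### 3.4. Step 4: Completion of the proof

Let $x_j$ be a particle nearest to $x$, so that $\Delta=|x-x_j|$. By the gap bound, $\sum_{k\ne j}|x-x_k|^{-2}\lesssim\epsilon^{-2}$. Hence (3.6), (3.8) and Lemma 3.2 give
$$\|f-\hat f_j\phi_j\|\lesssim|c|+\epsilon^{1/2}\|P\|,\qquad \|P\|\lesssim|c|+|\hat f_j| . \tag{3.9}$$

We next improve the bound on $\hat E_j$. We claim that, for each particle with $(t,x_j)$ in the neighborhood,
$$|\langle\phi_j,\mathbf g\rangle|\lesssim\|g\|_* . \tag{3.10}$$
To see this, take $x=x_j$ and a solution of (3.1) with $\|P\|=1$. One exists because there are $M$ equations in $M+1$ unknowns. By (3.8), $c=O(\epsilon^{1/2})$. Then (3.9) gives $|\hat f_j|\gtrsim1$ and $\|\phi_j-f/\hat f_j\|\lesssim\epsilon^{1/2}$. Consequently
$$|\langle\phi_j,\mathbf g\rangle|\lesssim|\langle f,\mathbf g\rangle|+\|g\|_* .$$
On the other hand,
$$\sum_kf_k\overline{g(q_k)}=\frac1{2\pi i}\Big(\int_{\mathbb R-i\nu}-\int_{\mathbb R+i\nu}\Big)(\Phi(\zeta)-c)\,\overline{g(\bar\zeta)}\,d\zeta .$$
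This is $O(\|g\|_*)$ by Lemma 3.1(a) and (2.3), which proves (3.10).

Return to general $x$ and $P$, with $(t,\operatorname{Re}x)$ in a smaller neighborhood $\mathcal U$. There are two cases.

- If $\Delta\ge\epsilon$, then (3.8) gives $|\hat f_j|\lesssim|c|+\epsilon^{1/2}\|P\|$. By (3.9), $\|P\|\lesssim|c|$.
- If $\Delta\le\epsilon$, then (3.6) and (3.10) give $\hat E_j=O(\epsilon\|P\|)$. By (3.8) and (3.9),
$$\|P\|\lesssim|\hat f_j|,\qquad c=\hat f_j\Big(\frac{x-x_j}{i\epsilon t}+O(\epsilon)\Big). \tag{3.11}$$

In either case one linear functional, $c$ or $\hat f_j$, is injective on the solution space of (3.1). That space is therefore one-dimensional, so $P_*\ne0$.

Take $P=P_*$, for which $c=D$. The two cases give assertion (2). In the disc $|x-x_j|<\epsilon/(2\Lambda)$, the function $\hat f_j$ is holomorphic in $x$ and has no zeros. Assertion (1) follows from (3.11) and Rouché's theorem. ∎

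## 4. Analysis away from the caustics. Proof of Theorem 1.3

By compactness it suffices to work near one point $(t_0,x_0)\notin\mathcal C$. Real-analytic functions of $x$, such as $\varphi_n$, are continued analytically to $|\operatorname{Im}x|\le\epsilon$.

### 4.1. Step 1: Expansion of integrals

We have $a_-<0<a_+$ precisely on the intervals $(y_{2j-1},y_{2j})$. On each of the $M+1$ complementary intervals, $a_+$ and $a_-$ have the same sign. For small $\delta$ we may choose the markers in their natural order. The finite ones lie above or below fixed interior points of these intervals, according as the common sign is negative or positive.

Replace the row $I_j$ by $I_j-I_{j-1}$, where $I_0:=0$. This changes neither $D$ nor $P_*$. For the term $e^{-iS_\sigma/\epsilon}$ of (1.5), deform the path from $b_{j-1}$ to $b_j$ slightly above $\mathbb R$ where $a_\sigma<0$, and slightly below where $a_\sigma>0$. The only saddle points crossed by the two terms are $y_{2j-1}$ and $y_{2j}$.

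Write $\Pi:=\Pi_+\Pi_-$. By (2.1) and $a_+-a_-=2\pi t\rho_0$,
$$|G(y_n)|^2=\frac{2\pi t\rho_0(y_n)\,|a'_{\sigma_n}(y_n)|}{|\Pi'(y_n)|}.$$
Thus the density and the curvature of the exponent cancel from the steepest descent amplitude, and
$$(I_j-I_{j-1})[P]=-\pi t\sqrt\epsilon\,\Big(\sum_{n=2j-1}^{2j}\frac{e^{i\varphi_n}P(y_n)}{|\Pi'(y_n)|^{1/2}}+O(\epsilon\|P\|)\Big). \tag{4.1}$$

### 4.2. Step 2: Simplification of the determinant

Expand $D$ by multilinearity. Each term corresponds to a set $N$ containing one index from each pair $\{2j-1,2j\}$, and carries a Vandermonde determinant. The coefficient of $\prod_{n\in N}e^{i\varphi_n}$ is
$$\frac{\prod_{m<n;\ m,n\in N}(y_n-y_m)}{\prod_{n\in N}|\Pi'(y_n)|^{1/2}}=\prod_{n\in N,\ m\notin N}|y_n-y_m|^{-1/2}.$$
Put $\kappa_j=1$ if $2j-1\in N$, and $\kappa_j=-1$ otherwise. The last product is $\exp(\sum_{j<k}\beta_{jk}\kappa_j\kappa_k)$ times a factor independent of $N$. Hence
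$$D=\epsilon^{M/2}B\,\big(Z+O(\epsilon)\big), \tag{4.2}$$
where $B$ is holomorphic in $x$ and $|B|\asymp1$.

We claim that the $M$ leading functionals in (4.1) are linearly independent on polynomials of degree at most $M$, for all real phases $\varphi_n$. Let $P$ and $\tilde P$ lie in their common kernel. Since $\Pi'(y_{2j-1})<0<\Pi'(y_{2j})$, the numbers
$$w_n:=\frac{P(y_n)\overline{\tilde P(y_n)}}{\Pi'(y_n)}$$
satisfy $w_{2j-1}=-w_{2j}$. Recall that if $\deg H\le2M-1$, then $\sum_nH(y_n)/\Pi'(y_n)$ is the coefficient of $y^{2M-1}$ in $H$.

Suppose that $P\ne0$ and $\deg P\le M-1$, and let $c'$ be its coefficient of $y^{M-1}$. Taking $\tilde P=P$ gives
$$|c'|^2=\sum_ny_nw_n=\sum_j(y_{2j}-y_{2j-1})w_{2j}>0 .$$
For general $\tilde P$, the identity $\sum_nw_n=0$ then forces $\deg\tilde P\le M-1$. So either the coefficient of $y^M$ or that of $y^{M-1}$ is injective on the kernel. The kernel is one-dimensional, which proves the claim.

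By compactness in the phases, $\|P_*\|\gtrsim\epsilon^{M/2}$ for $|\operatorname{Im}x|\le c_1\epsilon$, where $c_1>0$ is small. If $C'$ is large and $\Delta\ge C'\epsilon^2$, Theorem 1.2(2) now shows that $|D|$ exceeds the error term in (4.2). Thus $Z$ has no zeros there. By Rouché's theorem, $Z$ has exactly one zero in each disc $|x-x_j|<C'\epsilon^2$. That zero is real, because $Z$ is real on $\mathbb R$. ∎

## 5. Analysis near the gradient catastrophe point. Proof of Theorem 1.4

Here $(t_0,x_0)=(t_c,x_c)$, so $J_+=1$, $J_-=0$ and $M=2$. Since $a_-(y_c)<0$, we have $\eta:=y_*-y_c>0$. The finite marker $b_1$ can be taken in the direction $3\pi/8$ from $y_c$.

### 5.1. Pearcey integrals

Let $\mathcal L_1$ and $\mathcal L_2$ be paths from $\infty e^{7\pi i/8}$ to $\infty e^{3\pi i/8}$ and to $\infty e^{-\pi i/8}$ respectively. Define
$$m_{nk}:=\int_{\mathcal L_n}\zeta^ke^{-i(\zeta^4-T\zeta^2-X\zeta)}\,d\zeta,\qquad m_n:=m_{n0},$$
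$$W:=m_2m_1'-m_2'm_1=i(m_{20}m_{11}-m_{21}m_{10}).$$
Primes in this subsection denote $\partial_X$. For real arguments, $m_1=\bar\tau$.

**Lemma 5.1.** *(a) $W=-\sqrt{\pi/2}\;e^{i\pi/4+iT^2/2}\,\tau$. (b) $\tau\ne0$ on $\mathbb R^2$.*

Part (a) is the Wronskian identity of [5, Section 5], in rotated variables. Its constant cancels in [5] but matters here, so we recompute it. The modulus we find differs from the one printed in the arXiv version of [5]. Part (b) is stated as a conjecture in [5]. We need it only to avoid excluding a zero set from Theorem 1.4.

*Proof.* (a) Integration by parts and differentiation under the integral sign give
$$4\tau'''+2T\tau'=iX\tau,\qquad \tau_T=i\tau'', \tag{5.1}$$
and the $m_n$ satisfy the complex conjugate equations. Put $V:=m_2'm_1''-m_2''m_1'$. Then
$$W''=V-\tfrac T2W,\qquad V'=\tfrac i4XW,\qquad W_T=i\big(V+\tfrac T2W\big).$$
Hence $e^{-iT^2/2}W$ satisfies (5.1).

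A solution of (5.1) is determined by its value and its first two $X$-derivatives at the origin. Indeed, these three quantities obey a closed linear system in $T$ along $X=0$.

Let $\omega:=e^{-i\pi/8}$ and $\gamma_k:=\frac14\omega^{k+1}\Gamma(\frac{k+1}4)$. At the origin,
$$m_{1k}=\big(i^{k+1}-(-1)^{k+1}\big)\gamma_k,\qquad m_{2k}=\big(1-(-1)^{k+1}\big)\gamma_k .$$
Using $\Gamma(\frac14)\Gamma(\frac34)=\pi\sqrt2$, we find there
$$\begin{aligned}
(W,W',W'')&=\tfrac14\big(-i\omega^3\sqrt\pi\,\Gamma(\tfrac14),\ \pi\sqrt2,\ -\omega\sqrt\pi\,\Gamma(\tfrac34)\big),\\
(\tau,\tau',\tau'')&=\tfrac14\big((1-i)\bar\omega\,\Gamma(\tfrac14),\ 2i\bar\omega^2\sqrt\pi,\ -(1+i)\bar\omega^3\,\Gamma(\tfrac34)\big).
\end{aligned}$$
The ratio of these triples is $-\sqrt{\pi/2}\,e^{i\pi/4}$.

(b) Let $T$ be real and $X=\xi+ib$. By (5.1),
$$\partial_\xi\big(4\operatorname{Re}(\bar\tau\tau'')-2|\tau'|^2+T|\tau|^2\big)=-b|\tau|^2 .$$
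The contour defining $\tau$ can be placed in $\operatorname{Im}\zeta\le-1$. So $\tau$ and its derivatives decay exponentially as $\xi\to+\infty$. At a zero of $\tau$ we therefore have
$$-2|\tau'|^2=b\int_\xi^\infty|\tau(T,\xi'+ib)|^2\,d\xi' .$$
Thus there are no zeros with $b>0$, and a real zero $(T_0,X_0)$ must have $\tau'=0$.

At such a zero $\tau''\ne0$, since otherwise (5.1) would give $\tau\equiv0$. From $\tau_T=i\tau''$ and Rouché's theorem, for $T$ near $T_0$ there are two zeros
$$X=X_0\pm\sqrt{-2i(T-T_0)}\,(1+o(1)).$$
One of them has positive imaginary part, which is a contradiction. ∎

### 5.2. Step 1: Normal form and expansion of integrals

Put $\mu:=t_c\lambda$, so that $\mu^4=24\epsilon/\gamma$. Taylor expansion gives
$$\frac{S_+(y_c+\mu\zeta)-S_+(y_c)}\epsilon=\zeta^4-\frac{t_c}t\big(T\zeta^2+X\zeta\big)+O(\mu|\zeta|^5). \tag{5.2}$$
In $D$ we may use the basis $1,\ y-y_c$. Write $2iI_n[(y-y_c)^k]=I^-_{nk}-I^+_{nk}$ according to (1.5).

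The integrals $I^-_{1k}$ can be taken along $\operatorname{Im}y=\delta$, where $\operatorname{Im}S_-<0$ up to $b_1$. We discard them, and we truncate the infinite tails of the other contours at fixed distant points. For real $t$ and $|\operatorname{Im}x|\le\epsilon$, this changes $D$ by $O(e^{-c_2/\epsilon})$ for some $c_2>0$. Call the resulting determinant $\tilde D$. It is holomorphic in both $t$ and $x$.

Take the path for $I^+_{nk}$ through $y_c$, along the rays of $\mathcal L_n$ nearby. At $(t_c,x_c)$ it can be chosen so that $\operatorname{Im}S_+<0$ at all its other points. On the rays, the quartic term of (5.2) dominates the others for large $|\zeta|$. The integral $I^-_{2k}$ has the single simple saddle point $y_*(t,x)$.

Uniformly for $(T,X)$ in bounded subsets of $\mathbb C^2$, we obtain
$$I^+_{nk}=\alpha_c\mu^{k+1}\big(m_{nk}+O(\mu)\big),\qquad I^-_{2k}=\alpha_*\big(\eta^k+O(\mu^2)\big),$$
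where
$$\alpha_c:=\frac{G(y_c)}{\sqrt{\rho_0(y_c)}}\,e^{-iS_+(y_c)/\epsilon},\qquad \alpha_*:=G(y_*)\sqrt{\frac{2\pi\epsilon t_c}{\rho_0(y_*)a_-'(y_*)}}\;e^{-iS_-(y_*(t,x))/\epsilon-i\pi/4}.$$
In these amplitudes, $G$ and $a_-'$ are evaluated at $(t_c,x_c)$. The error terms are holomorphic in $(T,X)$.

### 5.3. Step 2: Simplification of the determinant

Grouping the terms of the determinant by their exponential factors gives
$$-4\tilde D=\alpha_c^2\mu^3\big(iW+O(\mu)\big)-\alpha_c\alpha_*\mu\eta\big(m_1+O(\mu)\big). \tag{5.3}$$
At $(t_c,x_c)$ we have $\Pi_+=(y-y_c)^3$ and $\Pi_-=y-y_*$. By (2.1), for real $(t,x)$,
$$|\alpha_c\mu^2|^2=\frac{8\pi t_c^2\epsilon}\eta,\qquad |\alpha_*\eta|^2=\frac{4\pi^2t_c^2\epsilon}\eta .$$
The ratio $|\alpha_*\eta|/|\alpha_c\mu^2|=\sqrt{\pi/2}$ is independent of the data, and it matches the constant in Lemma 5.1(a). Therefore (5.3) becomes
$$-4\tilde D=\alpha_c^2\mu^3\big(iW+O(\mu)\big)\big(1-e^{i\Theta}\big),\qquad \Theta=\Theta_0+O(\epsilon^{1/4}), \tag{5.4}$$
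with $\Theta_0$ as in (1.9). By Lemma 5.1(b), this holds with $\Theta$ holomorphic in a fixed complex neighborhood of any given square in the real $(T,X)$-plane.

### 5.4. Step 3: Completion of the proof

We have
$$\epsilon\partial_x=\lambda\partial_X,\qquad \epsilon\partial_t=-r_c\lambda\partial_X+\tfrac12\lambda^2\partial_T,$$
and, at fixed $y$,
$$\partial_xS_\pm=\frac{x-y}t,\qquad \partial_tS_\pm=-\frac{(x-y)^2}{2t^2}.$$
Cauchy's estimates in $(T,X)$ allow us to differentiate the error term in (5.4). This gives
$$\begin{aligned}
\epsilon\Theta_x&=r_c-r_*+\lambda U+O(\epsilon^{1/2}),\\
\epsilon\Theta_t&=-\tfrac12(r_c^2-r_*^2)-r_c\lambda U+O(\epsilon^{1/2}).
\end{aligned} \tag{5.5}$$
All second derivatives of $\Theta$ in $(t,x)$ are $O(\epsilon^{-3/2})$. Note also that $r_c-r_*=\eta/t_c>0$.

For real $t$, the zeros of $\tilde D$ in $|\operatorname{Im}x|\le\epsilon$ are thus the simple solutions $\hat x_n(t)$ of $\Theta=2\pi n$. Each is within $O(\epsilon^{5/4})$ of the real solution of $\Theta_0=2\pi n$. By Rouché's theorem, the zeros of $D$ are exponentially close to the $\hat x_n$.

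Theorem 1.2 now matches consecutive particles with consecutive values of $n$:
$$x_j(t)=\hat x_n(t)+O(\epsilon^2).$$
By continuity, $n-j$ does not depend on $t$. This proves the assertion about the positions.

Since $\Theta$ increases by $2\pi$ from $\hat x_n$ to $\hat x_{n+1}$, (5.5) and the bound on $\Theta_{xx}$ give
$$\frac{2\pi\epsilon}{x_{j+1}-x_j}=r_c-r_*+\lambda U+O(\epsilon^{1/2}). \tag{5.6}$$

Implicit differentiation gives $\hat x_n'=-\Theta_t/\Theta_x$ and $\hat x_n''=O(\epsilon^{-1/2})$. By Lemma 2.1, the difference $x_j-\hat x_n$ therefore has second derivative $O(\epsilon^{-1})$, while the difference itself is $O(\epsilon^2)$. A difference quotient with step $\epsilon^{3/2}$ shows that its first derivative is $O(\epsilon^{1/2})$. Hence
$$\dot x_j=-\frac{\Theta_t}{\Theta_x}+O(\epsilon^{1/2})=\frac{r_c+r_*+\lambda U}2+O(\epsilon^{1/2}). \tag{5.7}$$
Adding and subtracting half of (5.6) yields (1.8). ∎
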